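\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\tr}{tr}

\title{Collinear Points, the Frobenius Trace,\\ and Families of Fano Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}{\bf Abstract}\end{center}

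{\small\noindent
In characteristic zero, the anti-plurigenera $h^0(-mK)$ are constant in a
smooth family of Fano varieties. We show that this fails at every prime $p$,
in mixed and in equal characteristic.

Given $p$ and $\mu$, we construct a smooth Fano scheme over $\ZZ$ whose first
$\mu$ anti-plurigenera all jump at $p$. Its reduction is a liftable Fano
variety which violates Kodaira vanishing, and one of its extremal contractions
does not commute with reduction. On a weak Fano variant, every anti-plurigenus
jumps. The extra sections are explicit covariants of binary forms.
}

\bigskip
\noindent{\large\bf Introduction}
\medskip

\noindent
Our examples are assembled from three classical objects.

{\bf Geometric:} the variety of $d$ collinear points in $\PP^{n-1}$. It
consists of the pairs formed by a line and an effective divisor of degree $d$
on that line. It is a $\PP^d$-bundle over the Grassmannian of lines, it is
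smooth over $\ZZ$, and it is Fano when $n>d(d+1)/2$. (For $d=2$ it is the
Hilbert scheme of two points.)

{\bf Algebraic:} the $SL(2)$-invariant polynomials
$\Phi(f;\ell_1,\dots,\ell_n)$ in one binary form $f$ of degree $d$ and $n$
linear forms $\ell_i$. These are the sections of the line bundles on that
variety. We shall need only those which are linear in $f$.

{\bf Arithmetic:} for a power $q$ of a prime $p$, the functional
$$
\tau(F)=\mbox{coefficient of } (xy)^{q-1} \mbox{ in } F
$$
on binary forms $F$ of degree $2q-2$. This is the trace of Frobenius on $\PP^1$,
which tests whether $F$ defines a Frobenius splitting \cite{MR}. It is
$SL(2)$-invariant modulo $p$, but not over $\ZZ$.

\medskip

The problem we address is whether the numbers $h^0(-mK)$, $m\geq 1$, are
constant in a smooth family of Fano varieties. In characteristic zero they are,
by Kodaira vanishing. In fact the whole Cox ring varies flatly, even for
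$\QQ$-factorial terminal fibers \cite{dFH}, although not for all singular
Fano varieties \cite{T1}. In residue characteristic $p$ the numbers are
constant whenever the special fiber satisfies Kodaira vanishing. This is so if
it is Frobenius split \cite{MR}, or if it lifts to the Witt vectors of length
two and has dimension at most $p$ \cite{DI}. For threefolds, see \cite{KT}.

Two kinds of negative results are known. Kodaira vanishing can fail on an
individual smooth Fano variety (\cite{HL}, \cite{LR}, \cite{Kov}, \cite{T2},
\cite{WW}). These examples are built from inseparable maps, and some of them
provably do not lift to characteristic zero \cite{T2}. Also, plurigenera can
jump in families whose fibers are not Fano (\cite{Suh}, \cite{Br},
\cite{Kol}). In a related direction, Petrov \cite{P} showed that the
degeneration theorem of \cite{DI} fails for liftable varieties of dimension
$p+1$. As far as we know, the problem for smooth Fano families has remained
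open in both mixed and equal characteristic, as has Kodaira vanishing for Fano
varieties which lift to characteristic zero.

We answer these questions in the negative for every $p$. Theorem \ref{mixed}
gives smooth Fano schemes over $\ZZ$, with rational fibers and very ample
$-K$, on which $h^0(-mK)$ jumps at $p$ for all $m$ up to any prescribed bound.
By Serre vanishing no Fano family can jump for all $m$, but we obtain this for
a smooth family on which $-K$ is big and globally generated. The same
calculation yields an extremal contraction whose target has a non-normal
fiber. Theorem \ref{equal} does all this over the affine line in
characteristic $p$. Theorem \ref{split} shows that even a globally $F$-regular
smooth Fano variety can specialize to a smooth Fano variety which violates
Kodaira vanishing.

The closest earlier work is Totaro's \cite{T2}. His Fano varieties are the
projectivizations of the Frobenius pull-back of the tautological bundle on a
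Grassmannian of lines. We keep his base, and replace the Frobenius pull-back by
a divided power, which exists over $\ZZ$. The homomorphisms of $SL(2)$-modules
which we get from $\tau$ are well known (cf.\ \cite{CP}), as is the dependence
on the characteristic of the cohomology of homogeneous bundles (\cite{An},
\cite{RV}). What has to be done is to produce jumps after a {\em positive}
twist, with a bundle whose first Chern class is smaller than the index of the
base. For this we multiply $\tau$ by brackets in new variables, and show by a
contraction of tensors that the product still does not lift.

The dimensions of the examples are tabulated in section \ref{table}.

\medskip
\noindent{\small
{\bf Contents.}\quad
{\bf 1.} Definitions\quad
{\bf 2.} The family over the integers\
{\bf 2.1} Jumping theorem\
{\bf 2.2} The Frobenius trace\
{\bf 2.3} Proof of Prop \ref{key}\
{\bf 2.4} The extremal contraction\quad
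{\bf 3.} The family over the line\quad
{\bf 4.} The family of endomorphisms\quad
{\bf 5.} Numerical results\
{\bf 5.1} Dimensions and ranges\
{\bf 5.2} Collinear points\
{\bf 5.3} Questions\quad
{\bf 6.} Appendix: Polynomial representations\quad
References}

\section{Definitions}

Throughout, $p$ is a prime and $k$ is an algebraically closed field of
characteristic $p$. The base ring $R$ is $\ZZ$, or $k[\lambda]$, or a
localization of one of these, or a field. A {\em smooth Fano family} is a
smooth projective $R$-scheme with geometrically connected fibers and ample
$-K$. A smooth projective variety $Y$ {\em violates Kodaira vanishing} if
$H^i(Y,K+A)\neq0$ for some ample $A$ and some $i>0$.

Let $\cV$ be a vector bundle on a flat projective scheme over $\ZZ$ or
$k[\lambda]$. Let $o$ be the closed point $p=0$ or $\lambda=0$ of the base,
and $\eta$ the generic point. We say that $\cV$ {\em jumps} if
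$h^0(\cV_o)>h^0(\cV_\eta)$. After localizing at $o$, with uniformizer
$\varpi$, we have exact sequences
$$
0\to H^i(\cV)/\varpi\to H^i(\cV_o)\to H^{i+1}(\cV)[\varpi]\to0 ,
$$
and $H^0(\cV)$ is free. The cases $i=0,1$ and Nakayama's lemma give:

\begin{lem}\label{jump}
We always have $h^0(\cV_o)\geq h^0(\cV_\eta)$. The bundle $\cV$ jumps if and
only if some section of $\cV_o$ does not lift over the local ring of $o$, and
then $H^1(\cV_o)\neq0$. If a direct summand of $\cV$ jumps, so does $\cV$.
\end{lem}

For $n>r$, let $G$ be the Grassmannian of rank $r$ quotients of $R^n$, with
universal quotient $\cQ$ and $\OO(1)=\det\cQ$. Its canonical bundle is
$\OO(-n)$. Put $E=R^r$ and $M=\Hom(R^n,E)$. We write a point of $M$ as
$\ell_\bullet=(\ell_1,\dots,\ell_n)$ with $\ell_i\in E$. The surjective maps
form a $GL(E)$-torsor over $G$. So a representation $N$ of the group scheme
$GL(E)$, free of finite rank over $R$, defines a vector bundle $\cN$ on $G$,
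and $E$ defines $\cQ$. The non-surjective maps have codimension
$n-r+1\geq2$ in $M$. Therefore
\begin{equation}\label{sections}
H^0(G,\cN(b))=\{\mbox{polynomial maps }\Phi:M\to N\ \mid\
\Phi(g\ell_\bullet)=\det(g)^b\,g\,\Phi(\ell_\bullet)\}.
\end{equation}
If $\Phi$ is such a map, then so is each of its multihomogeneous components in
$\ell_1,\dots,\ell_n$.

On the projective bundle $\PP(\cN)=\Proj\Sym\cN$ we write $\xi$ for the
tautological class and $h$ for the pull-back of $\OO(1)$. If $\cN$ has rank
$\rho$ and determinant $\OO(e)$, then
\begin{equation}\label{bundle}
-K=\rho\,\xi+(n-e)h,\qquad
H^i(\PP(\cN),t\xi+bh)=H^i(G,(\Sym^t\cN)(b))\quad(t\geq0).
\end{equation}
Call $N$ {\em polynomial} if the action extends to the monoid $\End(E)$. Then
$\cN$ is globally generated (see the Appendix), so $\PP(\cN)$ embeds in the
product of $G$ with a projective space. In this case $\xi$ is globally
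generated, and $t\xi+bh$ is very ample for $t,b\geq1$.

Except in section \ref{endo} and the Appendix we take $r=2$. We regard $E$ as
the space of linear forms $\ell=ux+vy$, so that $\Sym^dE$ is the space of
binary forms of degree $d$. The {\em bracket} of two linear forms is
$[\ell\,\ell']=uv'-vu'$. Each $[\ell_i\ell_{i'}]$ is a section of $\OO(1)$.

A pair of integers $(c,q)$ is {\em admissible} if $q$ is a power of $p$,
$$
0\leq c\leq q-2,\qquad\mbox{and}\qquad p\nmid\binom{c}{i}\quad\mbox{for }0\leq i\leq c .
$$
For example, $(1,q)$ is admissible for every power $q\geq3$ of $p$. To an
admissible pair and an integer $n\geq3$ we attach the numbers
$$
s=q-1-c,\qquad d=2q-2-c,\qquad \delta=\frac{d(d+1)}2,
$$
$$
j=\Big\lfloor\frac{n-1}{2}\Big\rfloor,\qquad \mu=cj-s .
$$
Thus $s\geq1$ and $d=c+2s>c$. If $c\geq1$ and $n>\delta$, then
$j\geq d>s$, so $\mu\geq1$. For fixed $(c,q)$ with $c\geq 1$, the number
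$\mu$ tends to infinity with $n$.

Finally, let
$$
D=(\Sym^d E^\vee)^\vee\cong(\Sym^dE)^\vee\otimes{\det}^d
$$
be the $d$-th divided power of $E$. It is a polynomial representation. Its
bundle $\cD$ has rank $d+1$ and determinant $\OO(\delta)$, and $\PP(\cD)$ is
the variety of $d$ collinear points.

\section{The family over the integers}

\subsection{Jumping theorem}\label{statement}

Take $R=\ZZ$, an admissible pair $(c,q)$ with $c\geq1$, and $n>\delta$. Define
$$
X=\PP(\OO\oplus\OO(n-\delta-1)\oplus\cD),\qquad
X'=\PP(\OO\oplus\OO(n-\delta)\oplus\cD).
$$
Our main result is

\begin{thm}\label{mixed}
(a) $X$ is a smooth Fano family over $\ZZ$ with very ample $-K$. Its fibers are
rational, of dimension $2n+d-2$ and Picard number two.\\
(b) For $1\leq m\leq\mu$ we have
$$
h^0(X_{\FF_p},-mK)>h^0(X_\QQ,-mK),\qquad H^1(X_{\FF_p},-mK)\neq0 .
$$
In particular $X_{\FF_p}$ violates Kodaira vanishing.\\
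(c) $X'$ is smooth over $\ZZ$, its anticanonical bundle is globally generated
and big on each fiber, and the two assertions displayed in (b) hold on $X'$
for every $m\geq1$.\\
(d) Let $X\to Z$ be the contraction defined by $\xi$ over $\ZZ_{(p)}$. On the
generic fiber it is a birational extremal contraction. The special fiber of
$Z$ is integral but not normal.
\end{thm}

Everything follows from one statement on the Grassmannian, which we prove in
the next two sections.

\begin{prop}\label{key}
Let $(c,q)$ be admissible, with $c=0$ allowed, and let $n\geq3$. Then
$\cD(b)$ jumps for $-s\leq b\leq\mu$.
\end{prop}

We first deduce (a), (b) and (c). Both bundles defining $X$ and $X'$ come from
polynomial representations of rank $d+3$. By (\ref{bundle}),
$$
-K_X=(d+3)\xi+h,\qquad -K_{X'}=(d+3)\xi .
$$
The first class is very ample and the second is globally generated. The fibers
are Zariski-locally trivial $\PP^{d+2}$-bundles over a Grassmannian of
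dimension $2n-4$. This proves (a).

\medskip\noindent
{\bf Claim:} On $X$ and on $X'$, the line bundle $t\xi+bh$ jumps whenever
$t\geq1$ and $-s\leq b\leq\mu$.

\medskip\noindent
Indeed, for any $a$ the bundle $\Sym^t(\OO\oplus\OO(a)\oplus\cD)$ has the direct
summand $\Sym^{t-1}\OO\otimes\cD=\cD$. Now apply (\ref{bundle}), Proposition
\ref{key} and Lemma \ref{jump}. (Using a cone to carry one jump into all
multiples is a known device; compare \cite{Kol}.)

\medskip

Since $-mK_X=m(d+3)\xi+mh$, the Claim and Lemma \ref{jump} give the display in
(b). This contradicts Kodaira vanishing because $-mK=K+(m+1)(-K)$. The case
$b=0$ gives the same assertions for every $-mK_{X'}$.

The case $t=1$, $b=-s$ shows that $\xi-sh$ is effective on the special fiber
of $X$ and of $X'$. There
$$
2\xi=(\xi+sh)+(\xi-sh)
$$
is ample plus effective, so the nef class $\xi$ has positive top
self-intersection. This number is the same on all fibers. Hence $\xi$ is big
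on every fiber of $X$ and of $X'$, which completes (c). Part (d) is proved in
section \ref{contraction}.

\subsection{The Frobenius trace}

By (\ref{sections}), a section of $\cD(b)$ is a polynomial
$\Phi(f;\ell_1,\dots,\ell_n)$, linear in $f\in\Sym^dE$, such that
$$
\Phi(gf;g\ell_1,\dots,g\ell_n)=\det(g)^{b+d}\,\Phi(f;\ell_1,\dots,\ell_n).
$$
We write down such polynomials in characteristic $p$. Recall that $\tau(F)$ is
the coefficient of $(xy)^{q-1}$ in $F\in\Sym^{2q-2}E$.

\begin{lem}\label{trace}
In characteristic $p$ we have $\tau(gF)=\det(g)^{q-1}\tau(F)$.
\end{lem}

\noindent{\bf Proof.}
The ideal $(x^q,y^q)$ of $\Sym E$ is stable under $GL(E)$. In degree $2q-2$
the quotient by this ideal is one-dimensional, with basis $(xy)^{q-1}$, and
$\tau$ is the quotient map. So $GL(E)$ acts on the quotient by a power of the
determinant. The diagonal matrices show that the exponent is $q-1$.
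\hfill$\Box$

\medskip

Since $d+c=2q-2$, we may apply $\tau$ to $f\ell^c$. For $\ell=ux+vy$ and
$0\leq i\leq c$ we find
\begin{equation}\label{values}
\tau\big(x^{q-1-c+i}y^{q-1-i}\cdot\ell^c\big)=\binom ci u^{c-i}v^i .
\end{equation}
By the Lemma, $\tau(f\ell_1^c)$ is a nonzero section of $\cD(b)$ over $\FF_p$
for $b=q-1-d=-s$. As $2j+1\leq n$, we may multiply it by $cj$ brackets and
form
$$
\Phi=\tau(f\ell_1^c)\,[\ell_2\ell_3]^c\,[\ell_4\ell_5]^c\cdots[\ell_{2j}\ell_{2j+1}]^c
\ \in\ H^0(G_{\FF_p},\cD(\mu)).
$$

\subsection{Proof of Proposition \ref{key}}\label{zigzag}

Put $\Lambda=\ZZ_{(p)}$. We will show that $\Phi$ does not lift over $\Lambda$.

\medskip\noindent
{\bf Removing the brackets.}
Let $P=\Sym^cE^\vee$ be the $\Lambda$-module of homogeneous polynomials of
degree $c$ in $(u,v)$. The power of the bracket is an $SL(2)$-invariant tensor
$$
\gamma=[\ell\,\ell']^c=\sum_{i=0}^c e_i\otimes e_i'\ \in P\otimes P,
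$$
where
$$
e_i=u^{c-i}v^i,\qquad e_i'=(-1)^i\binom ci u^iv^{c-i}.
$$
By admissibility, both $\{e_i\}$ and $\{e_i'\}$ are bases of $P$. So $\gamma$
defines an equivariant isomorphism $P^\vee\to P$, namely
$\phi\mapsto\sum_i\phi(e_i)e_i'$. Its inverse is $w\mapsto\beta(w,\cdot)$ for an
invariant bilinear form $\beta$ on $P$, and by construction
$$
(\beta\otimes1)(w\otimes\gamma)=\sum_i\beta(w,e_i)\,e_i'=w\qquad(w\in P).
$$
This is the usual zigzag identity for a self-dual module. Let
$$
C=\beta^{\otimes j}\otimes1:\ P^{\otimes(2j+1)}\longrightarrow P
$$
be the $SL(2)$-map which contracts the factors
$(1,2),(3,4),\dots,(2j-1,2j)$. Applying the identity $j$ times gives
\begin{equation}\label{contract}
C(w\otimes\gamma^{\otimes j})=w .
\end{equation}

\medskip\noindent
{\bf The case $b=\mu$.}
Suppose that $\Phi$ is the reduction of a section $\tilde\Phi$ over $\Lambda$.
Replace $\tilde\Phi$ by its component of degree $c$ in each of
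$\ell_1,\dots,\ell_{2j+1}$ and degree $0$ in any remaining variable. This is
again a section which lifts $\Phi$, and we may read it as an $SL(2)$-map
$$
\tilde\Phi:\Sym^dE\longrightarrow P^{\otimes(2j+1)} .
$$
Over $\QQ$, the modules $\Sym^dE$ and $P$ are irreducible of different
dimensions. As $P$ has no torsion, it follows that $C\circ\tilde\Phi=0$. But
by (\ref{contract}), the reduction of $C\circ\tilde\Phi$ modulo $p$ is the map
$f\mapsto\tau(f\ell^c)$, which is nonzero by (\ref{values}). So $\Phi$ does
not lift.

\medskip\noindent
{\bf The case of general $b$.}
For $-s\leq b\leq\mu$, multiply $\tau(f\ell_1^c)$ by only $b+s$ of the $cj$
brackets occurring in $\Phi$. This gives a section of $\cD(b)$ over $\FF_p$.
If it had a lift, the product of that lift with the other brackets would lift
$\Phi$. So it has none, and $\cD(b)$ jumps by Lemma \ref{jump}.
\hfill$\Box$

\subsection{The extremal contraction}\label{contraction}

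We prove Theorem \ref{mixed}(d), working over the local ring of $o$. Let
$\varphi:X\to Z$ be the Stein factorization of the morphism defined by $\xi$.
Thus
$$
Z=\Proj\bigoplus_{t\geq0}H^0(X,t\xi)
$$
is flat and projective, and it has an ample line bundle $\OO_Z(1)$ which pulls
back to $\xi$.

On $X_\eta$ the class $\xi$ is big. It is not ample, since it is trivial on the
copy of $G$ defined by the summand $\OO$. As $X_\eta$ is Fano of Picard number
two, $\varphi_\eta$ is a birational extremal contraction.

The special fiber $Z_o$ is $\Proj$ of the ring $\bigoplus_tH^0(X,t\xi)/\varpi$.
This is a subring of the domain $\bigoplus_tH^0(X_o,t\xi)$, so $Z_o$ is
integral. By flatness, $Z_o$ has the dimension and the degree of $Z_\eta$, and
this degree is the top self-intersection of $\xi$. The surjection
$\varphi_o:X_o\to Z_o$ therefore has degree one.

Suppose $Z_o$ were normal. Then $\varphi_{o*}\OO_{X_o}=\OO_{Z_o}$, and for
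large $t$ we would get
$$
h^0(X_o,t\xi)=h^0(Z_o,\OO(t))=h^0(Z_\eta,\OO(t))=h^0(X_\eta,t\xi).
$$
This contradicts the Claim with $b=0$, and Theorem \ref{mixed} follows.
\hfill$\Box$

\section{The family over the line}

Now let $R=k[\lambda]$, and keep $(c,q)$ and $n$ as in Theorem \ref{mixed}.

\begin{thm}\label{equal}
There are smooth projective families $X$ and $X'$ over $k[\lambda]$ for which
all the assertions of Theorem \ref{mixed} hold, with the fibers over
$\lambda=0$ and over $k(\lambda)$ in place of those over $\FF_p$ and $\QQ$,
and with $k[\lambda]_{(\lambda)}$ in place of $\ZZ_{(p)}$. In each family, the
fibers over the closed points $\lambda\neq0$ are all isomorphic.
\end{thm}

Sections \ref{statement} and \ref{contraction} used only three properties of
$\cD$: it comes from a polynomial representation of rank $d+1$, its
determinant is $\OO(\delta)$, and its twists by $-s\leq b\leq\mu$ jump. It is
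enough to find a bundle over $k[\lambda]$ with these properties which is
constant for $\lambda\neq0$.

From now on $P$, $\gamma$ and $C$ denote the objects of section \ref{zigzag}
taken over $k$. Put
$$
W=P\otimes{\det}^{q-1}\cong\Sym^cE\otimes{\det}^s .
$$
By Lemma \ref{trace} and (\ref{values}), the map
$$
\partial:\Sym^dE\longrightarrow W,\qquad \partial f=\tau(f\ell^c),
$$
is equivariant and surjective. Let $\cK$ be the kernel of the resulting map
$\Sym^d\cQ\to\cW$. Over $k[\lambda]$, define
$$
\cE=\ker\big(\Sym^d\cQ\oplus\cW\longrightarrow\cW,\quad (f,w)\mapsto\partial f-\lambda w\big).
$$
The corresponding representation is a submodule of a polynomial
representation, with free quotient, so it is polynomial. It has rank $d+1$, and
$\det\cE=\det\Sym^d\cQ=\OO(\delta)$. The restrictions of $\cE$ to the fibers
are
$$
\cE_\lambda\cong\Sym^d\cQ\quad(\lambda\neq0),\qquad\cE_0=\cK\oplus\cW .
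$$
So $h^0(\cE_0(b))-h^0(\cE_\eta(b))$ is the dimension of the cokernel of the map
in the following lemma. The lemma therefore proves Theorem \ref{equal}.

\begin{lem}\label{coker}
For $-s\leq b\leq\mu$, the map
$\partial:H^0(G,(\Sym^d\cQ)(b))\to H^0(G,\cW(b))$ is not surjective.
\end{lem}

\noindent{\bf Proof.}
By (\ref{sections}), a section of $\cW(b)$ is a polynomial
$\Psi(\ell;\ell_1,\dots,\ell_n)$, homogeneous of degree $c$ in $\ell$, which
transforms by $\det^{b+q-1}$. Thus
$$
\Psi=[\ell\,\ell_1]^c\,[\ell_2\ell_3]^c\cdots[\ell_{2j}\ell_{2j+1}]^c
$$
is a section of $\cW(\mu)$. Suppose $\Psi=\partial\Theta$. Passing to a
multihomogeneous component, we may assume that $\Theta$ is an
$SL(2)$-invariant element of $\Sym^dE\otimes P^{\otimes(2j+1)}$. Then
$\theta=(1\otimes C)\Theta$ is an invariant element of $\Sym^dE\otimes P$, and
by (\ref{contract})
$$
(\partial\otimes1)\theta=(1\otimes C)\Psi=\gamma\neq0 .
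$$
So $\theta$ is a nonzero $SL(2)$-map $P^\vee\to\Sym^dE$. Its image contains a
nonzero form fixed by the unipotent group $x\mapsto x$, $y\mapsto y+tx$. Such
a form is a multiple of $x^d$, which has weight $d$. But the weights of
$P^\vee$ are at most $c<d$, a contradiction.

For smaller $b$, omit $\mu-b$ of the $cj$ brackets which do not involve
$\ell$. If the resulting section were in the image of $\partial$, so would be
$\Psi$. \hfill$\Box$

\medskip

The proof of the Lemma needs only $n\geq3$. For odd $p$ and $(c,q)=(p-2,p)$,
the bundle $\cK$ is the Frobenius pull-back of $\cQ$. The case $n=p+2$, $b=1$
then says that $H^1(\cK(1))\neq0$, which is the non-vanishing proved by Totaro
\cite[Theorem 2.1]{T2}.

\section{The family of endomorphisms}\label{endo}

We have made no claim about vanishing on the general fiber in Theorem
\ref{equal}. Replacing the trace of Frobenius by the trace of a $p\times p$
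matrix gives a family whose general fiber is globally $F$-regular. Such a
variety is Frobenius split, and so satisfies Kodaira vanishing.

\begin{thm}\label{split}
For every $p$ there is a smooth Fano family $Y$ over $k[\lambda]$ such that
$Y_\lambda$ is globally $F$-regular for all $\lambda\in k^*$, while $Y_0$
violates Kodaira vanishing.
\end{thm}

\noindent{\bf Proof.}
Take $r=p$ and $n\geq p^2+2$. Let $Y=\PP(\cN)$, where
$$
\cN=\ker\big(\End\cQ\oplus\OO\longrightarrow\OO,\quad(A,w)\mapsto\tr A-\lambda w\big)\otimes\OO(1).
$$
Since $\End E\otimes\det\cong E\otimes\bigwedge^{p-1}E$, this bundle comes from
a polynomial representation. It has rank $p^2$ and determinant $\OO(p^2)$. So
$-K=p^2\xi+(n-p^2)h$ is ample.

\medskip\noindent
{\bf The special fiber.}
Let $\End_0\cQ$ be the bundle of traceless endomorphisms, so that
$\cN_0(-1)=\End_0\cQ\oplus\OO$. Apply (\ref{sections}) with $g$ a scalar
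matrix. It shows that a section of $\End\cQ$ is a constant map $M\to\End E$,
and equivariance then forces its value to be a scalar. A scalar has trace zero
in rank $p$. So the section $1$ of $\OO$ is not the trace of a global
endomorphism, and $H^1(G,\End_0\cQ)\neq0$. By (\ref{bundle}) we get
$H^1(Y_0,\xi-h)\neq0$, although
$$
(\xi-h)-K=(p^2+1)\xi+(n-p^2-1)h
$$
is ample.

\medskip\noindent
{\bf The other fibers.}
For $\lambda\neq0$ we have $\cN_\lambda\cong(\End\cQ)(1)$. We use Hashimoto's
theorem \cite{Ha}: if $H$ is a connected reductive group over $k$, and $V$ is a
finite-dimensional $H$-module such that $\Sym V$ has a good filtration, then
$(\Sym V)^H$ is strongly $F$-regular. Take $H=SL(E)$ and
$$
S=k[M]\otimes\Sym(\End E)=(\Sym E^\vee)^{\otimes n}\otimes\Sym(E\otimes E^\vee).
$$
Symmetric powers of $E^\vee$ are dual Weyl modules. The Cauchy filtration
\cite{ABW} of $\Sym(E\otimes E^\vee)$ has as its factors tensor products of two
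dual Weyl modules. Good filtrations are preserved by tensor products
\cite[II.4.21]{J}, so $S$ has one, and $S^H$ is strongly $F$-regular.

By (\ref{sections}) and (\ref{bundle}), the space $H^0(Y_\lambda,t(\xi+h))$ is
the part of $S^H$ of bidegree $(2pt,t)$. So the section ring of the ample class
$\xi+h$ is a direct summand of $S^H$, and it is strongly $F$-regular too
\cite{HH}. This means that $Y_\lambda$ is globally $F$-regular \cite{Sm}.
\hfill$\Box$

\section{Numerical results}

\subsection{Dimensions and ranges}\label{table}

Take $n=\delta+1$ in Theorem \ref{mixed} or \ref{equal}. The fibers of $X$ then
have dimension $d^2+2d$, and $h^0(-mK)$ jumps for $1\leq m\leq\mu$, with $\mu$
as follows.
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c|c}
p&(c,q)&d&\mbox{dimension}&\mu\\ \hline
2&(1,4)&5&35&5\\
3&(1,3)&3&15&2\\
5&(3,5)&5&35&20\\
\mbox{odd}&(p-2,\,p)&p&p^2+2p&(p-2)\lfloor\delta/2\rfloor-1\\
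\mbox{any}&(p^e-1,\,p^{e+1})&(2p-1)p^e-1&d^2+2d&
(p^e-1)\lfloor\delta/2\rfloor-(p-1)p^e
\end{array}
$$
In the last row $e\geq1$, and the pair is admissible because
$\binom{p^e-1}{i}\equiv(-1)^i$ modulo $p$. As $e$ grows, $\mu$ is asymptotic to
$d^3/(8p-4)$. Hence:

\begin{cor}
Fix $p$. There are smooth Fano families over $\ZZ$, of relative dimensions
$\nu\to\infty$ and with very ample $-K$, on which $h^0(-mK)$ jumps at $p$ for
all
$$
1\leq m\leq(1-o(1))\,\frac{\nu^{3/2}}{8p-4}.
$$
In particular, no lower bound on $m$ which is linear in the dimension restores
the invariance of $h^0(-mK)$.
\end{cor}

Products make the failure larger in other ways.

\begin{cor}
Let $\Sigma$ be a finite set of primes and $B$ a positive integer. There is a
smooth Fano family $Y$ over $\ZZ$ such that
$$
h^0(Y_{\FF_p},-mK)>B\cdot h^0(Y_\QQ,-mK),\qquad H^i(Y_{\FF_p},-mK)\neq0
$$
for all $p\in\Sigma$ and all $1\leq m,i\leq B$.
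\end{cor}

\noindent{\bf Proof.}
For each $p\in\Sigma$ choose a family as in Theorem \ref{mixed} with
$\mu\geq B$, and let $Y_1$ be their product. By the K\"unneth formula and Lemma
\ref{jump}, the bundle $-mK_{Y_1}$ jumps at every $p\in\Sigma$ for
$1\leq m\leq B$. On those fibers it has nonzero $H^0$ and $H^1$. Now take for
$Y$ a high power of $Y_1$, and apply the K\"unneth formula again.
\hfill$\Box$

\subsection{Collinear points}

If one wants only the failure of Kodaira vanishing, the two line bundle
summands in the definition of $X$ can be dropped.

\begin{cor}
The following are smooth Fano families over $\ZZ$ whose fiber over $\FF_p$
violates Kodaira vanishing.\\
(a) For $p=2$, the Hilbert scheme of two points of $\PP^4$, of dimension $8$.\\
(b) For odd $p$, the variety of $p$ collinear points of $\PP^{p(p+1)/2}$, of
dimension $p^2+2p-2$.
\end{cor}

\noindent{\bf Proof.}
Both are $\PP(\cD)$ for the admissible pair $(p-2,p)$, which has $d=p$ and
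$s=1$. In (a) we have $n=5$ and $-K=3\xi+2h$. By Proposition \ref{key}, the
class $\xi-h=K+(4\xi+h)$ jumps. In (b) we have $n=\delta+1$ and
$-K=(p+1)\xi+h$, and the class $\xi=K+((p+2)\xi+h)$ jumps. Now use Lemma
\ref{jump}. \hfill$\Box$

\medskip

In case (a) the extra section is easy to see. The non-reduced pairs of points
form the divisor of the discriminant $a_1^2-4a_0a_2$ of the quadratic form
$a_0x^2+a_1xy+a_2y^2$. Modulo $2$ the discriminant acquires the square root
$a_1=\tau$.

\subsection{Questions}

We have not found the least dimension in which these phenomena occur. Over
$\ZZ_p$ it must exceed $p$, by \cite[Corollaire 2.8]{DI}, whereas our examples
have dimension about $p^2$. The square comes from
$c_1(\cD)=d(d+1)/2$, which has to be smaller than the index of the
Grassmannian. Is there a smooth Fano family over $\ZZ_p$, of dimension linear
in $p$, with a jumping anti-plurigenus?

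Our examples also all have Picard number at least two, since they are built
from projective bundles. We do not know whether the anti-plurigenera can jump
in a smooth Fano family over $\ZZ_p$ of Picard number one.

\section{Appendix: Polynomial representations}

The following standard fact was used to see that our families are Fano. We
include the proof because the bundles $\cE_0$ and $\cN_0$ are defined as
kernels.

\begin{lem}
If $N$ is a polynomial representation of $GL(E)$ over $R$, then the bundle
$\cN$ on $G$ is generated by its global sections.
\end{lem}

\noindent{\bf Proof.}
Let $\sigma:\End(E)\to\End(N)$ be the polynomial, multiplicative map which
extends the action. For a coordinate inclusion $\iota:E=R^r\to R^n$ and
$z\in N$, the map
$$
M\longrightarrow N,\qquad\ell_\bullet\longmapsto\sigma(\ell_\bullet\circ\iota)\,z
$$
is polynomial and equivariant. By (\ref{sections}) it is a section of $\cN$.
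Where $\ell_\bullet\circ\iota$ is invertible, these sections give a frame of
$\cN$ as $z$ runs over a basis of $N$. As $\iota$ varies, these open sets
cover $G$. \hfill$\Box$

\end{document}
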